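\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Cond}{\mathsf{Cond}}
\newcommand{\bias}{\mathsf{bias}}

\title{Three Source Extractors and Two Source Condensers\\ with Nearly Exponentially Small Error}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random function extracts from a few independent $n$-bit sources with error $\eps$ once their min-entropy is $O(\log(n/\eps))$. Li (FOCS 2023) matched this explicitly for constant $\eps$. For small $\eps$ and low entropy rate, the known three source extractors and two source condensers need entropy polynomial in $\log(1/\eps)$, so their error is $2^{-k^{\Omega(1)}}$ at entropy $k$.

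We make the dependence on $\log(1/\eps)$ linear. For every $k\ge C\log^3 n$ we construct:
\begin{itemize}
\item An explicit three source extractor with error $2^{-\Omega(k/\log^2 n)}$ and output length $0.99k$. The exponent of the error is optimal up to the factor $O(\log^2 n)$. Two independent sources suffice if one of them is a block source with two blocks.
\item An explicit two source condenser with the same error $\eps$, output length $1.99k$, and entropy gap $0.01\log(1/\eps)$.
\end{itemize}
Both come from an explicit function of two sources that has $m=\Omega(k/\log^2 n)$ output bits and takes no value with probability above $2^{-0.99m}$.

The main tool is a correlation breaker whose errors multiply across correlated executions. It runs a radix sort on the executions by alternating extraction, so that their entropy appears in opposite orders in the two sources.
\end{abstract}

\section{Introduction}
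This paper is about the error of extractors for independent sources. We review the problem first and then state our results.

\paragraph{Extractors for independent sources.} An \emph{$(n,k)$ source} is a random variable on $\zo^n$ with min-entropy at least $k$, meaning that no value has probability above $2^{-k}$. One such source does not allow deterministic extraction, but several independent ones do.

\begin{definition}
A function $f:(\zo^n)^s\to\zo^m$ is an \emph{$s$ source condenser} for entropy $k$, with error $\eps$ and \emph{entropy gap} $g$, if its output on any $s$ independent $(n,k)$ sources is $\eps$-close in statistical distance to an $(m,m-g)$ source. It is an \emph{extractor} if $g=0$. It is \emph{explicit} if it is computable in time polynomial in $n$.
\end{definition}

For any constant $s\ge2$, the entropy needed for extraction is $\Theta(\log(n/\eps))$. Explicit constructions began with two sources of entropy rate about $1/2$ \cite{CG88,Bou05}. Chattopadhyay and Zuckerman \cite{CZ19} reached polylogarithmic entropy with polynomially small error. After many improvements, Li \cite{Li23} reached entropy $O(\log n)$ with constant error. The first open problem in \cite{Li23} is to lower the error, ideally to exponentially small, and to lengthen the output. This matters in cryptography, where $\log(1/\eps)$ is the security parameter.

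\paragraph{The error.} Two recent papers treat two sources of high entropy. Li \cite{Li26} gives asymptotically optimal extractors for every constant entropy rate. Doron and Goodman \cite{DG26} handle entropy $n^{1-c}$, for some constant $c>0$, with error $2^{-n^{\Omega(1)}}$.

At lower entropy, a third source is known to give negligible error. Following \cite{BKSSW05,Rao06,Li13}, Li \cite{Li15} constructed a three source extractor for polylogarithmic entropy with error $2^{-k^{\Omega(1)}}$. With two sources one can settle for a condenser. Ben-Aroya, Cohen, Doron and Ta-Shma \cite{BCDT19} obtained entropy gap $o(\log(1/\eps))$ for entropy $\mathrm{polylog}(n/\eps)$. In both results the entropy is a polynomial in the security parameter, whereas a linear function should suffice. To our knowledge, error $2^{-k^{1-o(1)}}$ was not known in either model, even for $k=n^{0.1}$.

\subsection{Our Results}
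Our main theorem is a two source condenser with no error at all and nearly linear output length. Throughout, $n\ge2$ and all entropies are at most $n$.

\begin{theorem}\label{thm:main}
For every constant $\eta>0$ there is a constant $C$ such that for all $m\ge1$ and $k\ge Cm\log^2n$ there is an explicit function $\Cond:\zo^n\times\zo^n\to\zo^m$ with the following property. For all independent $(n,k)$ sources $X,Y$ and every $z\in\zo^m$,
\[\Pr[\Cond(X,Y)=z]\le 2^{-(1-\eta)m}.\]
\end{theorem}

\paragraph{Three source extractors.} The output of $\Cond$ is good enough to seed an extractor.

\begin{theorem}\label{thm:three}
For every constant $0<\gamma<1$ there is a constant $C$ such that the following holds for all $0<\eps\le 1/n$, $k\ge C\log^2 n\cdot\log(1/\eps)$ and $k'\ge C\log(1/\eps)$. There is an explicit function of three $n$-bit strings, with $\lfloor(1-\gamma)k'\rfloor$ output bits, whose value on $(X,Y,Z)$ is $\eps$-close to uniform whenever
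\begin{itemize}
\item $X$ and $Y$ are $(n,k)$ sources, and $Y$ is independent of $(X,Z)$;
\item $Z$ is an $(n,k')$ source conditioned on each value of $X$.
\end{itemize}
\end{theorem}

In particular, for every $k\ge C\log^3n$ there is an explicit three source extractor with error $2^{-\Omega(k/\log^2n)}$. This is $2^{-k^{1-o(1)}}$ as soon as $k=(\log n)^{\omega(1)}$.

\paragraph{Two source condensers.} With two general sources we can keep almost all the entropy.

\begin{theorem}\label{thm:long}
For every constant $0<\gamma<1$ there is a constant $C$ such that for all $0<\eps\le1/n$ and $k\ge C\log^2n\cdot\log(1/\eps)$ there is an explicit two source condenser for entropy $k$ with output length $2\lfloor(1-\gamma)k\rfloor$, error $\eps$, and entropy gap $\gamma\log(1/\eps)$.
\end{theorem}

Hence an attack that succeeds with probability $\eps$ against a uniform key succeeds with probability at most $2\eps^{1-\gamma}$ against this output.

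These results do not fully solve the problem in \cite{Li23}. They lose a factor of $\log^2 n$, and for two general sources the entropy gap is not zero. For one bit with constant error \cite{Li23} is stronger, and so is \cite{Li26} at constant entropy rate.

\subsection{Overview of the Techniques}

\paragraph{Where the polynomial loss comes from.} We follow the outline of \cite{Li15,CZ19}. The two sources produce $N=\mathrm{poly}(n)$ bits, which we call \emph{players}, and a resilient function combines them. We use majority, as Cohen and Schulman \cite{CS16} did, on $m$ disjoint groups of players. To bound the probability of one $m$-bit output we must understand parities of $t=\Theta(m)$ players, to within an error of $N^{-\Theta(t)}$.

The usual tool is a correlation breaker \cite{Li13,Coh15,CGL16}. Its analysis shows that \emph{one} execution is almost uniform given $t$ others. The messages of that execution must then be $\Omega(t\log N)$ bits long, and the analysis conditions on $t$ such messages. This costs at least $t^2$ bits of entropy.

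\paragraph{Our new ideas.} We keep all messages at $O(\log n)$ bits, and collect a factor of $N^{-\Omega(1)}$ from each of $\Omega(t)$ executions. We call the executions \emph{threads}. There are three steps.

First, we do not try to bound every parity. The low degree Fourier coefficients that we need have size about $N^{-|T|/2}$ at a set $T$ of players, so a weighted bound suffices. A counting argument shows that in all but a few sets $T$, a constant fraction of the threads start with jointly unpredictable messages. The remaining threads may be copies of these, or arbitrary functions of them.

Second, we find a condition under which the remaining threads are harmless. Each thread $p$ ends with a string $U_p$ from $X$ and a string $V_p$ from $Y$, and outputs their inner product. Suppose $U_p$ is unpredictable given the \emph{earlier} $U$'s, and $V_p$ is unpredictable given the \emph{later} $V$'s. Then $p$ contributes its own small factor to the bias of the parity, whatever the other threads do (Lemma~\ref{lem:opposite}). The orders must be opposite. With equal orders, a second thread could copy the first and cancel it.

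Third, we produce the two orders by sorting. A round of alternating extraction \cite{DP07} preserves the order in which the messages are unpredictable. Now let each thread use one bit of its name to choose between an earlier and a later message. This choice is the look-ahead step of \cite{DW09}, as used in Cohen's flip-flop \cite{Coh15}. We show that it performs a stable partition of the order, and that it loses any $j$ threads with probability exponentially small in $j\log n$. Going through the bits of the name gives a radix sort. We sort upwards and read off the $U_p$, and then sort downwards and read off the $V_p$.

\subsection{Organization of the Paper}
Section~\ref{sec:prelim} fixes notation and states the results we quote. Section~\ref{sec:tools} proves three general lemmas. Section~\ref{sec:players} constructs and analyzes the players. Section~\ref{sec:cond} proves Theorem~\ref{thm:main}, and Section~\ref{sec:app} derives the other two theorems. Section~\ref{sec:conc} lists open problems.

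\section{Preliminaries}\label{sec:prelim}
Logarithms are to base $2$. The \emph{density} of a set $H\subseteq\zo^\ell$ is $|H|/2^\ell$. For a sequence $(W_p)$ indexed by an ordered set, $W_{<p}$ denotes the entries before $p$, and $W_{>p}$ those after $p$.

\subsection{Probability Distributions}
We measure unpredictability separately at each outcome.

\begin{definition}
Let $W\in\zo^\ell$ and $F$ be jointly distributed. At an outcome where $W=w$ and $F=f$, we say that $W$ is \emph{$\sigma$-light given $F$} if $\Pr[W=w\mid F=f]\le2^{\sigma-\ell}$. \emph{Light} means $1$-light.
\end{definition}

For fixed $f$, the values that are not $\sigma$-light have density at most $2^{-\sigma}$. Also,
\begin{equation}\label{eq:heavy}
\text{if $W$ is $\delta$-close to uniform, then }\Pr[W\text{ is not light}]\le2\delta,
\end{equation}
since a probability $\pi>2^{1-\ell}$ satisfies $\pi\le2(\pi-2^{-\ell})$.

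\begin{lemma}\label{lem:seq}
Let $H_0,\dots,H_t$ be random variables, each determining the previous one. Let $\mathcal A_p$ be an event determined by $H_p$, with $\Pr[\mathcal A_p\mid H_{p-1}]\le2^{-\lambda}$ always. If $K$ counts the events that occur, then $\E[2^{\lambda K}\mid H_0]\le2^t$.
\end{lemma}
\begin{proof}
We have $\E[2^{\lambda\one_{\mathcal A_p}}\mid H_{p-1}]\le 2$. Apply this for $p=t,\dots,1$.
\end{proof}

When $\lambda$ and $t$ are understood, we call a count $K$ \emph{rare given $\tau$} if $\E[2^{\lambda K}\mid\tau]\le2^t$ for every value of $\tau$. It is then also rare given any function of $\tau$.

\subsection{Prerequisites from Previous Work}
A function $\Ext:\zo^n\times\zo^d\to\zo^\ell$ is a \emph{strong $(\kappa,\eps)$-extractor} if, for every $(n,\kappa)$ source $Z$, the distance of $\Ext(Z,s)$ from uniform is at most $\eps$ on average over $s\in\zo^d$. Truncating the output or adding unused seed bits preserves this property.

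\begin{theorem}[\cite{GUV09}]\label{thm:guv}
For every $0<\gamma<1$ there is an integer $C_\gamma\ge1$ such that an explicit strong $(\kappa,\eps)$-extractor $\zo^n\times\zo^d\to\zo^\ell$ exists whenever $\kappa,d\ge C_\gamma\log(n/\eps)$ and $\ell\le(1-\gamma)\kappa$.
\end{theorem}

We use the standard sampling property of extractors.

\begin{lemma}\label{lem:samp}
Let $\Ext$ be a strong $(\kappa,\eps)$-extractor, and for each seed $s$ let $H_s$ be a set of outputs with density at most $\mu$. Then fewer than $2^\kappa$ strings $x$ satisfy $\Pr_s[\Ext(x,s)\in H_s]>\mu+\eps$.
\end{lemma}
\begin{proof}
Otherwise the uniform distribution on these strings violates the definition.
\end{proof}

\begin{theorem}[Somewhere condensers \cite{BKSSW05,Raz05,Zuc07}]\label{thm:sw}
For all constants $\beta,\delta>0$ there are a constant $c$ and explicit maps $\Gamma_1,\dots,\Gamma_c:\zo^a\to\zo^{d_0}$, where $\Omega(a)\le d_0\le a$, with the following property. On every $(a,\delta a)$ source, their joint output is $2^{-\Omega(a)}$-close to a convex combination of distributions in each of which some coordinate has min-entropy at least $(1-\beta)d_0$.
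\end{theorem}

\begin{theorem}[\cite{DGJSV10}]\label{thm:maj}
For every $\eta>0$ there is an integer $D$ such that for every odd $P$ there is a polynomial $Q$ of degree at most $D$ on $\{\pm1\}^P$ with $Q(y)\ge\one[\sum_iy_i>0]$ for all $y$, and $\E Q\le 1/2+\eta$ under the uniform distribution.
\end{theorem}

By hypercontractivity, a polynomial of degree at most $D$ on the uniform cube satisfies $\|Q\|_2\le e^D\|Q\|_1$ \cite[Theorem 9.22]{OD14}.

\section{Many Correlated Extractions}\label{sec:tools}
In this section $\lambda\ge3$ and $d\ge1$ are integers, and
\begin{equation}\label{eq:par}
\sigma=\lambda+2,\qquad \Lambda=20\lambda d .
\end{equation}
The first lemma says that light seeds give light outputs, in the same order.

\begin{lemma}\label{lem:step}
Let $\Ext$ be a strong $(k/2,2^{-3\lambda})$-extractor, and let $Z,Z'$ be independent given $\tau$. For $p\in[t]$, let $F_p$ be a function of $(\tau,Z')$, and let the seed $S_p$ be a function of $(\tau,F_p)$. Let $G$ be a function of $(\tau,Z)$. Fix $I\subseteq[t]$. Put $O_p=\Ext(Z,S_p)$ for $p\in I$, and let $O_p$ be empty otherwise. Call
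\[\mathcal C_p=(\tau,S_1,\dots,S_t,G,O_{<p})\]
the \emph{context} of $p$. Then the number of $p\in I$ for which all of the following hold is rare given $\tau$:
\begin{enumerate}
\item $S_p$ is $\sigma$-light given $(\tau,F_{<p})$;
\item $Z$ has min-entropy at least $k/2$ conditioned on the value of $\mathcal C_p$;
\item $O_p$ is not light given $\mathcal C_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $\tau$, and let $H_p=(G,F_1,\dots,F_p,O_1,\dots,O_p)$. Conditioning on $H_{p-1}$ constrains $Z'$ through $F_{<p}$. It constrains $Z$ through $G$ and through the outputs at the seeds $S_{<p}$, which are now fixed. So $Z$ and $Z'$ stay independent, and $Z'$ has its law given $F_{<p}$. Conditioning on $\mathcal C_p$ puts the same constraints on $Z$, and so gives $Z$ the same law. In particular, the event in the lemma is determined by $H_p$.

Suppose this law has min-entropy at least $k/2$. For a seed $s$, let $\delta_s$ be the distance of $\Ext(Z,s)$ from uniform. By \eqref{eq:heavy}, the conditional probability of the event is at most
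\[2^{\sigma}\,\E_s[2\delta_s]\le2^{\sigma+1-3\lambda}\le2^{-\lambda}.\]
Now apply Lemma~\ref{lem:seq}.
\end{proof}

The second lemma says that long light strings remain hard to guess after short messages are revealed.

\begin{lemma}\label{lem:resist}
Let $W_1,\dots,W_t\in\zo^\Lambda$, $\tau$ and $R$ be jointly distributed, where $R$ is a string of $b$ bits. Let $L_p\subseteq\zo^\Lambda$ be a set of size at most $2^{3\Lambda/4}$ determined by $(\tau,R,W_{<p})$. Let $K$ count the $p$ such that $W_p$ is light given $(\tau,W_{<p})$ and $W_p\in L_p$. Then
\[\E[2^{\lambda K}\mid\tau]\le2^{(b+t)/(4d)}.\]
\end{lemma}
\begin{proof}
For a fixed string $r$, define $K_r$ in the same way using the sets determined by $(\tau,r,W_{<p})$. Take a set to be empty if it is undefined. Each counted event has conditional probability at most $2^{1-\Lambda/4}\le2^{-\Lambda/5}$. So Lemma~\ref{lem:seq} gives $\E[2^{\Lambda K_r/5}\mid\tau]\le2^t$. Since $K=K_R$, summing over $r$ gives $\E[2^{\Lambda K/5}\mid\tau]\le2^{b+t}$. Apply Jensen's inequality with the exponent $5\lambda/\Lambda=1/(4d)$.
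\end{proof}

The third lemma bounds a sum of inner products. Its proof adapts the tensorization of operator norms by Minkowski's inequality, as in Beckner \cite{Bec75}, to exponents that vary with the coordinate.

\begin{lemma}\label{lem:opposite}
Let $X,Y$ be independent. Let $U_1,\dots,U_t\in\zo^\Lambda$ be functions of $X$, and let $V_1,\dots,V_t\in\zo^\Lambda$ be functions of $Y$. Let $J\subseteq[t]$, and let $\mathcal A,\mathcal B$ be events determined by $X$ and by $Y$ respectively. Suppose that for every $p\in J$,
\begin{itemize}
\item on $\mathcal A$, the string $U_p$ is $(\Lambda/4)$-light given $U_{<p}$;
\item on $\mathcal B$, the string $V_p$ is $(\Lambda/4)$-light given $V_{>p}$.
\end{itemize}
Then $\bigl|\E[\one_{\mathcal A}\one_{\mathcal B}(-1)^{\sum_p\langle U_p,V_p\rangle}]\bigr|\le2^{-\Lambda|J|/4}$.
\end{lemma}
\begin{proof}
Put $f(u)=\Pr[U=u,\mathcal A]$ and $g(v)=\Pr[V=v,\mathcal B]$. Let $H$ be the $2^\Lambda\times2^\Lambda$ matrix with entries $(-1)^{\langle u,v\rangle}$. The expectation equals $\langle H^{\otimes t}f,g\rangle$.

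Set $r_p=r_p^*=2$ for $p\in J$. For $p\notin J$, set $r_p=1$ and $r_p^*=\infty$. We use three iterated norms, all with counting measure.
\begin{itemize}
\item $\|\cdot\|_{\to}$ takes the $\ell_{r_p}$ norm in coordinate $p$, for $p=t$ first and $p=1$ last.
\item $\|\cdot\|_{\gets}$ takes the same norms, for $p=1$ first and $p=t$ last.
\item $\|\cdot\|_{*}$ takes the $\ell_{r_p^*}$ norms, for $p=1$ first and $p=t$ last.
\end{itemize}
By H\"older's inequality, $|\langle H^{\otimes t}f,g\rangle|\le\|H^{\otimes t}f\|_*\|g\|_{\gets}$.

We have $f(u)\le\prod_p\mu_p(u_p\mid u_{<p})$, where $\mu_p$ is the conditional law of $U_p$, modified for $p\in J$ by replacing values above $2^{-3\Lambda/4}$ with zero. Each $\mu_p(\cdot\mid u_{<p})$ has $\ell_1$ norm at most $1$. For $p\in J$ it has $\ell_2$ norm at most $2^{-3\Lambda/8}$. Taking norms from the last coordinate to the first gives $\|f\|_\to\le2^{-3\Lambda|J|/8}$. In the same way $\|g\|_\gets\le2^{-3\Lambda|J|/8}$. So it suffices to prove, for every real function $f$, that
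\begin{equation}\label{eq:tensor}
\|H^{\otimes t}f\|_*\le2^{\Lambda|J|/2}\|f\|_\to .
\end{equation}

The norm $c_p$ of $H$ from $\ell_{r_p}$ to $\ell_{r_p^*}$ is $2^{\Lambda/2}$ if $p\in J$, and $1$ otherwise. This settles $t=1$. For $t>1$, let $h_u=H^{\otimes(t-1)}f(u,\cdot)$, and use the same symbols for the norms on coordinates $2,\dots,t$. Then
\[
\|H^{\otimes t}f\|_*\le c_1\Bigl\|\Bigl(\sum_u|h_u|^{r_1}\Bigr)^{1/r_1}\Bigr\|_*\le c_1\Bigl(\sum_u\|h_u\|_*^{r_1}\Bigr)^{1/r_1}.
\]
The second step is the triangle inequality for the iterated norm with exponents $r_p^*/r_1$. These are all at least $1$, because $r_p^*\ge2\ge r_1$. Applying the induction hypothesis to each $h_u$ gives \eqref{eq:tensor}.
\end{proof}

\section{A Correlation Breaker that Sorts}\label{sec:players}
The following theorem is the core of the paper.

\begin{theorem}\label{thm:players}
There is a constant $C$ such that the following holds for $k\ge C\log^2n$. There are integers $N$ and $w$, with $n^{20}\le N\le\mathrm{poly}(n)$ and $w=\Omega(k/\log^2n)$, and explicit functions $\chi_1,\dots,\chi_N:\zo^n\times\zo^n\to\{\pm1\}$, such that all independent $(n,k)$ sources $X,Y$ satisfy
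\[
\sum_{T\subseteq[N],\ 1\le|T|\le w}N^{-0.4|T|}\,|\bias(T)|\le N^{-0.1},\qquad\text{where }\ \bias(T)=\E\prod_{i\in T}\chi_i(X,Y).
\]
\end{theorem}

Since $n\ge k\ge C\log^2 n$, a large $C$ lets us assume that $n$ is large.

\subsection{The Construction}

\paragraph{Parameters.} Let $C_0=C_{1/2}$ be the constant of Theorem~\ref{thm:guv}, and let $\beta=1/(4C_0)$. Take $c$ and $\Gamma_1,\dots,\Gamma_c$ from Theorem~\ref{thm:sw}, with this $\beta$ and $\delta=0.1$. Choose $a=O(\log n)$ so that $a\ge20\log n$ and $d_0\ge2C_0\log n$. Put
\[
N=2^a,\qquad A=a+\lceil\log c\rceil,\qquad\lambda=24000\,cA,\qquad d=C_0(\lceil\log n\rceil+3\lambda).
\]
Define $\sigma$ and $\Lambda$ by \eqref{eq:par}, and let
\[w=\lfloor k/(100c\Lambda)\rfloor,\qquad \eps_0=2^{-2\beta d_0}.\]
Then $\Lambda=O(\log^2n)$, and we take $C$ large enough that $w\ge1$.

\paragraph{Sub-routines.} Theorem~\ref{thm:guv} provides:
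\begin{itemize}
\item a strong $(k/4,\eps_0)$-extractor $\Ext_0:\zo^n\times\zo^{d_0}\to\zo^d$;
\item a strong $(k/2,2^{-3\lambda})$-extractor $\Ext_1:\zo^n\times\zo^d\to\zo^\Lambda$;
\item a strong $(\Lambda/2,2^{-3\lambda})$-extractor $\Ext_2:\zo^\Lambda\times\zo^d\to\zo^d$.
\end{itemize}
We write $\Ext$ for the first $d$ output bits of $\Ext_1$.

Identify the set $[N]$ of \emph{players} with $\zo^a$. Player $i$ owns the $c$ \emph{threads} $(i,1),\dots,(i,c)$. Give all threads distinct $A$-bit names. For $0\le j<A$, let $e_j(p)$ be bit $j$ of the name of thread $p$, where bit $0$ is the least significant, and let $e_{A+j}(p)=1-e_j(p)$.

\begin{construction}
On input $(x,y)$, thread $p=(i,i')$ does the following.
\begin{enumerate}
\item Compute $M^0_p=\Ext_0(x,\Gamma_{i'}(i))$.
\item For each \emph{level} $j=0,\dots,2A-1$, compute
\begin{align*}
M_p^{6j+1}&=\Ext(y,M_p^{6j}), & M_p^{6j+2}&=\Ext(x,M_p^{6j+1}),\\
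M_p^{6j+3}&=\Ext(y,M_p^{6j+2}), & M_p^{6j+4}&=\Ext(x,M_p^{6j+3}),\\
W^j_p&=\Ext_1\bigl(y,M_p^{6j+2e_j(p)}\bigr), &&\\
M_p^{6j+5}&=\Ext_2(W^j_p,M_p^{6j+4}), & M_p^{6j+6}&=\Ext(x,M_p^{6j+5}).
\end{align*}
\item Compute $U_p=\Ext_1(x,M_p^{6A+1})$ and $V_p=\Ext_1(y,M_p^{12A})$.
\end{enumerate}
Player $i$ outputs $\chi_i(x,y)=\prod_p(-1)^{\langle U_p,V_p\rangle}$, where $p$ ranges over its threads.
\end{construction}

All of this takes polynomial time. Fix independent $(n,k)$ sources $X,Y$ for the rest of the section.

\subsection{Selecting Threads}
We first find threads whose initial messages are jointly unpredictable. Applying a somewhere condenser to the index of a player, in order to leave very few bad players, is an idea of Ben-Aroya, Doron and Ta-Shma \cite{BDT17}.

A \emph{history} $\pi$ is a list of at most $w$ threads, together with values of their messages $M^0_p$ that have positive joint probability. For a seed $s\in\zo^{d_0}$ and a string $x$, define
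\begin{align*}
H_{\pi,s}&=\{o:\Pr[\Ext_0(X,s)=o\mid\pi]>2^{\sigma-d}\},\\
B_\pi(x)&=\{s:\Ext_0(x,s)\in H_{\pi,s}\}.
\end{align*}
Given $x$ in the support of $X$ and a set $T$ of at most $w$ players, we select threads as follows. Start with the empty history $\pi$, and go through $T$ in increasing order. If $\Gamma_{i'}(i)\in B_\pi(x)$ for all $i'\in[c]$, skip player $i$. Otherwise, take the first $i'$ with $\Gamma_{i'}(i)\notin B_\pi(x)$, and append the thread $(i,i')$ and its message on input $x$ to $\pi$. Let $\Phi(x,T)$ be the set of selected threads.

\begin{lemma}\label{lem:select}
With probability at least $1-2^{-0.7k}$ over $x\sim X$, the following holds for every $r\le w$. At most $(2N^{0.2})^r$ sets $T$ of size $r$ have $|\Phi(x,T)|<r/10$.
\end{lemma}
\begin{proof}
Each $H_{\pi,s}$ has density at most $2^{-\sigma}\le\eps_0$. By Lemma~\ref{lem:samp}, for each $\pi$ there are fewer than $2^{k/4}$ strings $x$ for which $B_\pi(x)$ has density above $2\eps_0$. There are at most $2^{\Lambda w}\le2^{0.01k}$ histories. So, except with probability $2^{-0.7k}$, every $B_\pi(x)$ has density at most $2\eps_0\le2^{-\beta d_0}/4$. Fix such an $x$.

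Under any history, fewer than $N^{0.1}$ players would be skipped. Otherwise, apply Theorem~\ref{thm:sw} to a uniformly random one of them. All $c$ outputs lie in $B_\pi(x)$ with probability $1$, but the theorem bounds this probability by $1/4+2^{-\Omega(a)}$.

Choosing the elements of $T$ in increasing order now gives
\[\sum_{|T|=r}N^{-|\Phi(x,T)|}\le\bigl(N^{0.1}+N\cdot N^{-1}\bigr)^r\le(2N^{0.1})^r.\]
Each set counted in the lemma contributes at least $N^{-r/10}$ to the left side.
\end{proof}

\subsection{One Level of the Sort}
Fix a set $T$ of players with $1\le|T|\le w$. From now on we consider only their $t=c|T|$ threads. Note that $\Lambda t\le k/100$. Fix also a possible value $\Phi$ of $\Phi(X,T)$. We do \emph{not} condition on the event $\Phi(X,T)=\Phi$.

\paragraph{Orders.} Let $\prec_0$ list the threads of $\Phi$ in order of selection, followed by the other threads in any fixed order. Let $\prec_{j+1}$ list the threads with $e_j(p)=0$ and then those with $e_j(p)=1$, keeping the order $\prec_j$ within each class. This is radix sort. Hence $\prec_A$ is the increasing order of names, and $\prec_{2A}$ is the decreasing order.

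\paragraph{Transcripts.} Let $\tau_r$ consist of the messages $M^0,\dots,M^r$ of all $t$ threads, and let $\tau_{-1}$ be empty. The long strings $W^j_p,U_p,V_p$ are not part of the transcript. Given $\tau_{r-1}$, the vector $M^r$ is a function of $X$ if $r$ is even, and of $Y$ if $r$ is odd. By induction, $X$ and $Y$ are independent given any $\tau_r$.

Call $p$ \emph{alive at level $j$} if $M_p^{6j}$ is $\sigma$-light given $(\tau_{6j-1},M^{6j}_{\prec_jp})$. By the selection rule,
\begin{equation}\label{eq:start}
\text{if $\Phi(X,T)=\Phi$, then every thread of $\Phi$ is alive at level $0$.}
\end{equation}
Let $K_j$ be the number of threads alive at level $j$ but not at level $j+1$. It is determined by $\tau_{6j+6}$.

\paragraph{Entropy.} Below we apply Lemma~\ref{lem:step} seven times per level and twice more at the end. Each context consists of part of the transcript and at most one more string of at most $\Lambda$ bits per thread. Since $(12A+1)d\le\Lambda$, a context has at most $2^{2\Lambda t}$ values.

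Let $\mathcal E$ be the event that every one of these contexts takes a value of probability at least $2^{-k/2}$. On $\mathcal E$, condition 2 of Lemma~\ref{lem:step} always holds. A union bound gives
\begin{equation}\label{eq:E}
\Pr[\neg\mathcal E]\le(14A+2)\,t\cdot2^{2\Lambda t-k/2}\le2^{3\Lambda t-k/2}.
\end{equation}

\begin{lemma}\label{lem:level}
For each level $j$ there are ten counts, each rare given $\tau_{6j-1}$, whose sum is at least $K_j$ on $\mathcal E$.
\end{lemma}
\begin{proof}
Write $W_p=W^j_p$ and $e(p)=e_j(p)$. In this proof $W_{<p}$ refers to the new order $\prec_{j+1}$. We follow a thread $p$ that is alive at level $j$. We show that, on $\mathcal E$, it is alive at level $j+1$ unless one of the counts includes it.

\medskip\noindent\emph{Step 1: the short messages (four counts).} For $r=6j,\dots,6j+3$, apply Lemma~\ref{lem:step} to $\Ext$ in the order $\prec_j$. Take $\tau=\tau_{r-1}$, $F_p=S_p=M_p^r$ and $G$ empty, and let $I$ contain all threads. Unless $p$ is counted, $M_p^{r+1}$ is light given $(\tau_r,M^{r+1}_{\prec_jp})$ for each of these $r$.

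\medskip\noindent\emph{Step 2: the long strings (two counts).} Apply Lemma~\ref{lem:step} twice to $\Ext_1$, with $Z=Y$ and the order $\prec_j$.
\begin{itemize}
\item First take $\tau=\tau_{6j-1}$, $F_p=S_p=M_p^{6j}$, $I=\{p:e(p)=0\}$, and $G$ empty.
\item Then take $\tau=\tau_{6j+1}$, $F_p=S_p=M_p^{6j+2}$, $I=\{p:e(p)=1\}$, and $G=(W_q)_{e(q)=0}$. This $G$ is a function of $(\tau,Y)$, as required.
\end{itemize}
In both cases $(G,O_{<p})$ is exactly $W_{<p}$. So, unless $p$ is counted, $W_p$ is light given $(\tau_{6j+2e(p)},W_{<p})$.

\medskip\noindent\emph{Step 3: the intervening messages (two counts).} For a seed $s$, define
\begin{align*}
H_{p,s}&=\{o:\Pr[\Ext_2(W_p,s)=o\mid\tau_{6j+3},W_{<p}]>2^{\sigma-d}\},\\
L_p&=\{u\in\zo^\Lambda:\Pr_s[\Ext_2(u,s)\in H_{p,s}]>2^{-\lambda-1}\}.
\end{align*}
These sets are determined by $(\tau_{6j+3},W_{<p})$. Since $2^{-\sigma}+2^{-3\lambda}\le2^{-\lambda-1}$, Lemma~\ref{lem:samp} gives $|L_p|\le2^{\Lambda/2}$.

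Apply Lemma~\ref{lem:resist} to each class separately. For class $0$, take $\tau=\tau_{6j}$ and $R=(M^{6j+1},M^{6j+2},M^{6j+3})$. For class $1$, take $\tau=(\tau_{6j+2},(W_q)_{e(q)=0})$ and $R=M^{6j+3}$. In both cases $R$ has at most $3dt$ bits, so the count is rare. Unless $p$ is counted, $W_p\notin L_p$.

\medskip\noindent\emph{Step 4: passing to the new order (one count).} Let $B_p=\{s:\Ext_2(W_p,s)\in H_{p,s}\}$. Count the threads $p$ such that $W_p\notin L_p$, the seed $M_p^{6j+4}$ is light in the sense of Step 1, and $M_p^{6j+4}\in B_p$.

Condition on $\tau_{6j+3}$ and on all of $Y$. This fixes every $W_p$, $L_p$ and $B_p$. It leaves $M^{6j+4}$ with its law given $\tau_{6j+3}$, because $M^{6j+4}$ is then a function of $X$. Reveal these seeds in the old order $\prec_j$. Each counted event has conditional probability at most $2\cdot2^{-\lambda-1}$, so the count is rare by Lemma~\ref{lem:seq}.

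Revealing $M^{6j+4}$ does not change the law of $Y$ given $\tau_{6j+3}$. Hence, unless $p$ is counted, $M_p^{6j+5}$ is $\sigma$-light given $(\tau_{6j+4},W_{<p})$.

\medskip\noindent\emph{Step 5: the last message (one count).} Apply Lemma~\ref{lem:step} to $\Ext$ in the order $\prec_{j+1}$. Take $\tau=\tau_{6j+4}$, $Z=X$, $F_p=W_p$, $S_p=M_p^{6j+5}$ and $G$ empty, and let $I$ contain all threads. Unless $p$ is counted, $M_p^{6j+6}$ is light given $(\tau_{6j+5},M^{6j+6}_{\prec_{j+1}p})$. So $p$ is alive at level $j+1$.
\end{proof}

\subsection{The Bias of a Parity}

\begin{lemma}\label{lem:bias}
If $|\Phi|\ge|T|/10$, then
\[\Bigl|\E\Bigl[\one[\Phi(X,T)=\Phi]\prod_{i\in T}\chi_i(X,Y)\Bigr]\Bigr|\le6\cdot2^{-4At}+2^{-0.4k}.\]
\end{lemma}
\begin{proof}
Put $h=|\Phi|$, so that $h\ge t/(10c)$.

\medskip\noindent\emph{Losses during the sort.} Call a value of $\tau_{6j-1}$ \emph{typical} if $\Pr[\neg\mathcal E\mid\tau_{6j-1}]\le2^{-\lambda t}$. Let $K_j'=K_j$ if $\tau_{6j-1}$ is typical, and $K_j'=0$ otherwise. Lemma~\ref{lem:level}, H\"older's inequality and the bound $K_j\le t$ give
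\[\E[2^{\lambda K'_j/10}\mid\tau_{6j-1}]\le2^t+1\le2^{2t}.\]
The count $K'_j$ is determined by $\tau_{6j+6}$, and hence by $\tau_{6(j+2)-1}$. So these bounds multiply over the $A$ even levels, and also over the $A$ odd levels. By Cauchy--Schwarz, $K=\sum_jK_j'$ satisfies
\begin{equation}\label{eq:moment}
\E[2^{\lambda K/20}]\le2^{2At}.
\end{equation}
Let $\mathcal E'$ be the event that $\mathcal E$ holds and $\tau_{6j-1}$ is typical at all $2A$ levels. By \eqref{eq:E} and Markov's inequality,
\[\Pr[\neg\mathcal E']\le(1+2A\cdot2^{\lambda t})\,2^{3\Lambda t-k/2}\le2^{4\Lambda t-k/2}\le2^{-0.4k}.\]

\medskip\noindent\emph{Losses in the final strings.} From here on, $<$ is the increasing order of names. Call $p$ \emph{$U$-good} if $U_p$ is $(\Lambda/4)$-light given $(\tau_{12A},U_{<p})$. Call it \emph{$V$-good} if $V_p$ is $(\Lambda/4)$-light given $(\tau_{12A},V_{>p})$. On $\mathcal E$, a thread alive at levels $A$ and $2A$ has both properties, unless one of the following four counts includes it.
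\begin{enumerate}
\item The first count of Step 1 at level $A$. Outside it, $M_p^{6A+1}$ is light given $(\tau_{6A},M^{6A+1}_{<p})$.
\item The count of Lemma~\ref{lem:step} for $\Ext_1$, with $\tau=\tau_{6A}$, $Z=X$, $F_p=S_p=M_p^{6A+1}$ and the order $\prec_A$. Outside it, $U_p$ is light given $(\tau_{6A+1},U_{<p})$.
\item The count of Lemma~\ref{lem:resist} for the strings $U_p$, with $\tau=\tau_{6A+1}$. Here $R$ consists of all later messages, at most $6Adt$ bits. The set $L_p$ consists of the values of $U_p$ with probability above $2^{-3\Lambda/4}$ given $(\tau_{12A},U_{<p})$. Outside this count, $p$ is $U$-good.
\item The count of Lemma~\ref{lem:step} for $\Ext_1$, with $\tau=\tau_{12A-1}$, $Z=Y$, $F_p=S_p=M_p^{12A}$ and the order $\prec_{2A}$. Outside it, $p$ is $V$-good.
\end{enumerate}
Each of these counts also satisfies \eqref{eq:moment} in place of $K$. By Markov's inequality, each of the five quantities exceeds $h/20$ with probability at most
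\[2^{2At-\lambda h/400}\le2^{-4At}.\]

Let $\Phi_U$ and $\Phi_V$ be the sets of $U$-good and of $V$-good threads in $\Phi$. By \eqref{eq:start}, the probability that $\Phi(X,T)=\Phi$ and yet one of $\Phi_U,\Phi_V$ has size below $3h/4$ is at most $5\cdot2^{-4At}+2^{-0.4k}$.

\medskip\noindent\emph{Cancellation.} Condition on $\tau_{12A}$. The sources are then independent. The strings $U_p$, the set $\Phi_U$ and the set $\Phi(X,T)$ are functions of $X$. The strings $V_p$ and the set $\Phi_V$ are functions of $Y$.

For subsets $J_1,J_2\subseteq\Phi$ of size at least $3h/4$, apply Lemma~\ref{lem:opposite} with
\[\mathcal A=\{\Phi(X,T)=\Phi,\ \Phi_U=J_1\},\qquad\mathcal B=\{\Phi_V=J_2\},\qquad J=J_1\cap J_2.\]
We have $|J|\ge h/2$, and there are at most $4^h$ such pairs. Together they contribute at most $4^h2^{-\Lambda h/8}\le2^{-\lambda h}\le2^{-4At}$ in absolute value. Average over $\tau_{12A}$ and add the probability bounded above.
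\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:players}]
Split each $\bias(T)$ according to the value $\Phi$ of $\Phi(X,T)$. For $|T|=r$ there are at most $N^r2^{cr}$ pairs $(T,\Phi)$. In total there are at most $2^{c\Lambda w}\le2^{0.01k}$ pairs.

By Lemma~\ref{lem:select}, the pairs with $|\Phi|<|T|/10$ contribute at most
\[\sum_{r\ge1}N^{-0.4r}(2N^{0.2})^r+2^{0.01k-0.7k}\le4N^{-0.2}+2^{-0.6k}\]
to the weighted sum. By Lemma~\ref{lem:bias}, the other pairs contribute at most
\[\sum_{r\ge1}N^r2^{cr}\cdot6\cdot2^{-4Acr}+2^{0.01k-0.4k}\le12N^{-2}+2^{-0.3k}.\]
Since $k\ge100\Lambda\ge100a$, the total is at most $N^{-0.1}$ for large $n$.
\end{proof}

\section{Two Source Condenser}\label{sec:cond}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $\eta<1$. Let $D$ be the degree in Theorem~\ref{thm:maj} for error $\eta/4$. Take the players of Theorem~\ref{thm:players}, with $C$ so large that $w\ge mD$ and $n$ is large in terms of $\eta$.

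Since $m\le n\le N^{0.05}$, we can fix $m$ disjoint groups of players, each of the same odd size $P\ge N^{0.9}$. Output bit $b$ of $\Cond(x,y)$ is the majority of the $\chi_i(x,y)$ in group $b$. We write output bits as signs.

Let $Q$ be the polynomial of Theorem~\ref{thm:maj}. Averaging over permutations of the variables makes it symmetric. It is nonnegative, and its mean $\mu$ lies in $[1/2,1/2+\eta/4]$. Thus $\|Q\|_2\le e^D$. For $1\le|S|\le D$, Parseval's identity and symmetry give $\binom{P}{|S|}\widehat Q(S)^2\le e^{2D}$. Therefore, for large $n$,
\[\frac{|\widehat Q(S)|}{\mu}\le2e^D(D/P)^{|S|/2}\le N^{-0.4|S|}.\]

Fix $z\in\{\pm1\}^m$, and let $\chi^{(b)}\in\{\pm1\}^P$ be the vector of outputs of group $b$. At every input,
\[\one[\Cond(x,y)=z]\le\prod_{b=1}^mQ\bigl(z_b\,\chi^{(b)}\bigr).\]
Expand the right side into parities of players. Its degree is at most $mD\le w$, and its constant term is $\mu^m$. The coefficient of a set $T$ has absolute value at most $\mu^mN^{-0.4|T|}$. By Theorem~\ref{thm:players},
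\[\Pr[\Cond(X,Y)=z]\le\mu^m(1+N^{-0.1})\le2^{-m}\bigl((1+\eta/2)(1+N^{-0.1})\bigr)^m\le2^{-(1-\eta)m}.\qedhere\]
\end{proof}

\section{Applications}\label{sec:app}
In this section we put $m=\lceil3C_\gamma\log(1/\eps)\rceil$ and $\eta=\gamma/(8C_\gamma)$, so that
\[2^{\eta m}\le\eps^{-\gamma/2}.\]
Since $\eps\le1/n$, a seed of $m$ bits suffices for error $\eps^2$ in Theorem~\ref{thm:guv}. As before, a large $C$ makes $n$ large and $\eps$ small.

\subsection{Three Source Extractors}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Let $\Cond$ be the function of Theorem~\ref{thm:main} for entropy $k/2$ and $m$ output bits. Let $\Ext$ be a strong $(k',\eps^2)$-extractor with seed length $m$ and output length $\lfloor(1-\gamma)k'\rfloor$. On input $(x,y,z)$, output $\Ext(z,\Cond(x,y))$.

Call $x$ \emph{bad for $s$} if $\Pr[\Cond(x,Y)=s]>2^{-(1-\eta)m}$. Fewer than $2^{k/2}$ strings are bad for a given $s$, since otherwise the uniform distribution on them contradicts Theorem~\ref{thm:main}. So $X$ is bad for some $s$ with probability at most $2^{m-k/2}\le\eps/2$.

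Condition on any other value $X=x$. The seed $\Cond(x,Y)$ is then independent of $Z$, and $Z$ is an $(n,k')$ source. Each seed has probability at most $2^{\eta m}2^{-m}$. So the distance of the output from uniform is at most $2^{\eta m}\eps^2\le\eps/2$.
\end{proof}

\subsection{Two Source Condensers with Long Output}
Here we use the short output as a seed for the same sources that produced it. This technique is due to Gabizon, Raz and Shaltiel \cite{GRS06} and to Shaltiel \cite{Sha08}.

\begin{proof}[Proof of Theorem~\ref{thm:long}]
Put $\ell=\lfloor(1-\gamma)k\rfloor$. Let $\Ext$ be a strong $(k,\eps^2)$-extractor with seed length $m$ and output length $\ell$. Let $\Cond$ be the function of Theorem~\ref{thm:main} for entropy $\gamma k/2$ and $m$ output bits. With $S=\Cond(X,Y)$, output
\[(O,O')=(\Ext(X,S),\Ext(Y,S)).\]

For a possible value $(s,o,o')$ of $(S,O,O')$, put $\alpha=\Pr[\Ext(X,s)=o]$ and $\alpha'=\Pr[\Ext(Y,s)=o']$. The triples with $\min(\alpha,\alpha')<2^{-\ell-\gamma k/2}$ have total probability at most $2\cdot2^{m-\gamma k/2}\le\eps/2$. Discard them.

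For any other triple, condition on $\Ext(X,s)=o$ and $\Ext(Y,s)=o'$. This leaves two independent $(n,\gamma k/2)$ sources. By Theorem~\ref{thm:main}, the triple has probability at most $2^{\eta m-m}\alpha\alpha'$.

By \eqref{eq:heavy}, the remaining triples with $\max(\alpha,\alpha')>2^{1-\ell}$ therefore have total probability at most $2^{\eta m}\cdot4\eps^2\le\eps/2$. Discard these too.

Summing over $s$, each output $(o,o')$ now has mass at most $4\cdot2^{\eta m-2\ell}\le\eps^{-\gamma}2^{-2\ell}$. Because $\eps^{-\gamma}\ge1$, the discarded mass can be redistributed without exceeding this bound. So the output is $\eps$-close to a source with entropy gap $\gamma\log(1/\eps)$.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:conc}
For every $\eps\le1/n$, explicit three source extractors now come within a factor of $O(\log^2n)$ of the optimal entropy. Two questions stand out.

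The first is to remove the entropy gap for two general sources. Our proof sees the output only through polynomials that bound majority from above. These lose a constant factor per output bit, because they cannot follow a vote that is nearly tied.

The second is to remove the factor $\log^2n$. One logarithm is the number of levels in the sort. A version of the correlation breaker of \cite{Li23} whose errors multiply might save it. The other is the length of a message, which must offset the polynomial number of players. Saving it would give polynomially small error at entropy $O(\log n)$, and seems to need a different way of combining the players.

\end{document}
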